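\documentclass[12pt, leqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{mytheorem}{Theorem}
\renewcommand{\themytheorem}{\Alph{mytheorem}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\ar}{\partial}
\newcommand{\sem}{\setminus}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{On a Theorem of Wolff and the Dimension of Fatou Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge2$ and $1<p\ne2<\infty$. We show that in every bounded Lipschitz domain in $\R^n$ there is a bounded $p$-harmonic function whose nontangential limits exist only on a set of Hausdorff dimension less than $n-1$. In a half space, and in every bounded $C^1$ domain, the least possible dimension of this set is attained and equals a number $d(n,p)$ that does not depend on the domain and satisfies $(n-1)/2\le d(n,p)<n-1$. The same number is the least dimension of a set of positive, or of full, $p$-harmonic measure. This answers two questions of Akman, Lewis, and Vogel and proves a conjecture of Llorente, Manfredi, and Wu. Finally, we show that the boundary of a ball or half space is the union of three sets of $p$-harmonic measure zero.
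\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec1}

Fix $n\ge2$ and $1<p\neq2<\infty$. We write points of $\R^n$ as $z=(x,y)$ with $x\in\R^{n-1}$, and put $\R^n_+=\{y>0\}$ and $e_n=(0,1)$. Throughout, $\Om$ is either $\R^n_+$ or a bounded Lipschitz domain, $\delta(z)=\dist(z,\ar\Om)$, and $\dim$ is Hausdorff dimension. A function is $p$-harmonic if it is a continuous weak solution of
\begin{equation}
\nabla\cdot(|\nabla u|^{p-2}\nabla u)=0 .
\end{equation}
Its \emph{Fatou set} is the set of boundary points at which it has a nontangential limit. For a bounded harmonic function this set has full surface measure. Wolff for $p>2$, and then Lewis for $p<2$, showed that the nonlinear case is different.

\begin{theorem}[\cite{W,L}]\label{thm1.1}
There is a bounded $p$-harmonic function in $\R^2_+$ that has vertical limits almost nowhere. There is also a bounded positive one whose vertical limit is $0$ almost everywhere.
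\end{theorem}

The examples are gap series built from the following function.

\begin{theorem}[{\cite[Lemma 1]{W}, \cite{L}}]\label{thm1.2}
There is a bounded Lipschitz function $\Phi$ on $\overline{\R^2_+}$, $p$-harmonic in $\R^2_+$ and $1$-periodic in $x$, such that $\Phi(x,y)\to0$ uniformly as $y\to\infty$ and $\int_0^1\Phi(x,0)\,dx\ne0$.
\end{theorem}

For $E\subset\ar\Om$, the $p$-harmonic measure $\om_p(z,E)$ is the infimum of $\zeta(z)$ over all nonnegative $p$-superharmonic $\zeta$ in $\Om$ with $\liminf\zeta\ge1$ at each point of $E$. It is $p$-harmonic in $z$, so the statements $\om_p(E)=0$ and $\om_p(E)=1$ do not depend on $z$. Llorente, Manfredi, and Wu \cite{LMW} covered $\ar\R^2_+$ by finitely many sets of $p$-harmonic measure zero. Akman, Lewis, and Vogel carried this result and Theorem \ref{thm1.1} over to the unit disk in \cite{ALV}. In \cite{ALV2} they treated complements of planes of higher codimension and some more general equations.

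All of these theorems measure size by Lebesgue measure. In the other direction, Manfredi and Weitsman \cite{MW} and Fabes, Garofalo, Mar\'in-Malave, and Salsa \cite{FGMS} proved that the Fatou set of a bounded $p$-harmonic function in a smooth domain has dimension at least some $a(n,p)>0$. On regular trees Kaufman and Wu \cite{KW} found the least dimension of a Fatou set exactly; see \cite{KLW} for $p$-harmonic measure on trees. This led to the conjecture in \cite[section 4]{LMW} that in $\R^2_+$ the least dimension of a Fatou set equals the least dimension of a set of full $p$-harmonic measure, and is less than $1$. In \cite[section 6]{ALV} it is asked whether the dimension can be less than $1$ in the half plane or disk, and whether Theorem \ref{thm1.1} holds in the unit ball of $\R^n$ for $n\ge3$, $p\ne n$. We settle these problems.

The critical dimension is defined as follows. For $R\ge4$ let $B_R^+=B(0,R)\cap\R^n_+$ and $\Delta_R=\{(x,0):|x|\le R\}$. For an integer $N\ge2$ let $\mathcal D(R,N)$ be the family of nonempty intersections of $\Delta_R$ with the closed cubes of the grid $N^{-1}\mathbb Z^{n-1}$. Put
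\[
Z(\phi,R,N)=\sum_{I\in\mathcal D(R,N)}N^{\max_I\phi}.
\]
Call $s>0$ \emph{admissible} if there is $A<\infty$ such that, for every $R\geq 4$, there are infinitely many $N$ for which some $\phi$, $p$-harmonic in $B_R^+$ and continuous on its closure, satisfies
\begin{equation}\label{adm}
\phi\le A,\qquad \phi(e_n)\ge0,\qquad Z(\phi,R,N)\le N^s .
\end{equation}
Let $d=d(n,p)$ be the infimum of the admissible numbers. This definition is modelled on the formula of \cite{KW}.

We write $\hat g$ for the bounded $p$-harmonic function in $\Om$ with boundary values $g$, and $\HH^s_\infty(E)$ for the infimum of $\sum r_i^s$ over coverings of $E$ by open balls of radii $r_i$. A sequence of continuous, compactly supported functions $g_m:\ar\Om\to[0,1]$ is \emph{full} if $\hat g_m\to1$ locally uniformly in $\Om$. Our first theorem supplies the building blocks for all the examples.

\begin{mytheorem}\label{thmA}
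There is $\kappa=\kappa(p)>0$ such that
\begin{equation}\label{bounds}
\frac{n-1}2\le d(n,p)\le n-1-\kappa .
\end{equation}
Moreover, there is $d_\Om\in[d,n-1)$ such that for every $s>d_\Om$ some full sequence satisfies $\HH^s_\infty(\supp g_m)\to0$. If $\Om$ is $\R^n_+$ or a $C^1$ domain, then we can take $d_\Om=d$.
\end{mytheorem}

A curve ending at $\xi\in\ar\Om$ is nontangential if $|z-\xi|/\delta(z)$ is bounded on it. Let $BV(u)$ be the set of $\xi\in\ar\Om$ such that for every $a\ge1$
\begin{equation}\label{BV}
\sum\Big\{\ell(Q)\max_Q|\nabla u|:\ \ell(Q)\le1,\ \dist(\xi,Q)\le a\ell(Q)\Big\}<\infty,
\end{equation}
where $Q$ runs over the Whitney cubes of $\Om$ and $\ell(Q)$ is the side length. Two points in a nontangential region at $\xi$ are joined by a chain of cubes of this kind. Hence $BV(u)$ is contained in the Fatou set. Our main result is the following.

\begin{mytheorem}\label{thmB}
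\begin{enumerate}
\item[$(a)$] There are a $p$-harmonic function $u:\Om\to[0,1]$ and a set $E\subset\ar\Om$ with $\dim E\le d_\Om<n-1$ such that $\liminf u=0$ and $\limsup u=1$ along every nontangential curve ending in $\ar\Om\sem E$.
\item[$(b)$] There is a bounded positive $p$-harmonic function in $\Om$ that vanishes continuously on $\ar\Om$ outside a compact set of dimension at most $d_\Om$.
\item[$(c)$] Let $\Om$ be $\R^n_+$ or a $C^1$ domain. If $u$ is $p$-harmonic in $\Om$ and bounded above or below, then $\dim(BV(u)\cap B)\ge d$ for every ball $B$ centered on $\ar\Om$.
\end{enumerate}
\end{mytheorem}

Thus in a half space, a ball, or any bounded $C^1$ domain, the minimum dimension of the Fatou set of a bounded $p$-harmonic function is exactly $d$. The same is true if limits are taken along the normal. By \eqref{bounds}, this dimension is at least $(n-1)/2$ for every $p$.

\begin{mytheorem}\label{thmC}
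\begin{enumerate}
\item[$(a)$] There is a Borel set $F\subset\ar\Om$ with $\dim F\le d_\Om$, $\om_p(F)=1$, and $\om_p(\ar\Om\sem F)=0$.
\item[$(b)$] If $\Om$ is $\R^n_+$ or a $C^1$ domain, then $\om_p(E)=0$ whenever $\dim E<d$.
\item[$(c)$] If $\Om$ is $\R^n_+$ or a ball, then $\ar\Om=E_1\cup E_2\cup E_3$, where the $E_i$ are Borel sets with $\om_p(E_i)=0$, $\om_p(\ar\Om\sem E_i)=1$, and $\dim(\ar\Om\sem E_i)=d$.
\end{enumerate}
\end{mytheorem}

The number three is optimal for the ball, since by the comparison principle two null sets cannot cover the sphere.

In \cite{W,LMW,ALV} the frequencies grow very fast so that the errors are summable, and such constructions give no information on dimension. We keep the ratio of consecutive scales fixed, accept a small error at each scale, and absorb it by comparison with subsolutions.

The paper is arranged as follows. Section \ref{sec2} collects standard facts and proves a localization estimate. Theorems \ref{thmA}, \ref{thmB}, and \ref{thmC} are proved in sections \ref{sec3}, \ref{sec4}, and \ref{sec5}. Section \ref{sec6} lists what remains open.

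\section{Basic estimates and definitions for $p$-harmonic functions}\label{sec2}

The letter $c$ denotes constants $\geq 1$ depending only on $n,p,\Om$, unless other parameters are listed. We write $a\approx b$ if $c^{-1}\le a/b\le c$. Subsolutions and supersolutions are weak ones and are always continuous.

We use the following facts without comment; see \cite[Chapters 3, 6, 7, 9]{HKM} and \cite{T}. They are the comparison principle, Harnack's inequality, the estimate $|\nabla u(z)|\le cr^{-1}\sup_{B(z,r)}|u|$, the resulting compactness of bounded families of solutions, and the solvability of the Dirichlet problem in Lipschitz domains. Subsolutions are preserved by similarities, by maxima, and by increasing affine maps of the range. The next lemma follows from \cite[Theorem 6.44]{HKM} and comparison.

\begin{lemma}\label{holder}
There is $\alpha=\alpha(n,p,\Om)\in(0,1)$ with the following property. Let $\xi\in\ar\Om$ and $r>0$, with $r$ small if $\Om$ is bounded. Let $w\le M$, $M\geq0$, be a subsolution in $\Om\cap B(\xi,r)$ with $w\le0$ on $\ar\Om\cap B(\xi,r)$, continuously or in the Sobolev sense. Then $w(z)\le cM(|z-\xi|/r)^\alpha$.
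\end{lemma}

Letting $r\to\infty$ gives the maximum principle for bounded subsolutions in $\R^n_+$.

When $\Om=\R^n_+$, we let $C(\ar\Om)$ denote the continuous functions that equal a constant $f(\infty)$ outside a compact set. A bounded solution $u$ with such boundary values tends to $f(\infty)$ at infinity. Indeed, suppose that $\limsup_{z\to\infty}(u-f(\infty))>0$ is realized along $z_j$. By Lemma \ref{holder}, a subsequence of $u(|z_j|\,\cdot)$ converges to a nonconstant solution with an interior maximum, which is impossible. The lower limit is handled in the same way. So $\hat f$ is unique and increases with $f$.

\subsection{Localization}
Wolff \cite[Lemma 1.4]{W} used a Caccioppoli inequality for the difference of two solutions, with a bound involving their energies. A convex change of the dependent variable, familiar from proofs of comparison principles, removes that dependence.

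\begin{lemma}\label{energy}
Let $u$ be a subsolution and $v$ a supersolution in an open set $O$, with $|u|,|v|\le A$. Let $0\le\eta\in C_0^\infty(\R^n)$, and suppose $\limsup(u-v)\le0$ at each point of $\ar O\cap\supp\eta$. Then for $\ep>0$
\[
\int_O|\nabla(u-v-\ep)^+|^p\eta^p\,dz\le c(p,A,\ep)\int|\nabla\eta|^p\,dz .
\]
\end{lemma}

\begin{proof}
We may assume $0\le u,v\le1$ and $\ep<1$. Put $a=\ep/8$ and
\[
U=u+au^2,\qquad V=v-av^2+3a,\qquad w=(U-V)^+,\qquad\zeta=w\eta^p .
\]
Then $w\le1$, $w=0$ where $u-v\le a$, and $w\ge\ep/2$ where $u-v>\ep$. In particular $\zeta$ has compact support in $O$. Test the inequality for $u$ with $(1+2au)^{p-1}\zeta$ and the one for $v$ with $(1-2av)^{p-1}\zeta$, and subtract. With $J=|\nabla u|+|\nabla v|$ we obtain
\begin{align*}
\frac ac\int J^pw\eta^p&\le-\int\big\langle|\nabla U|^{p-2}\nabla U-|\nabla V|^{p-2}\nabla V,\nabla\zeta\big\rangle\\
&\le c\int J^{p-1}w\eta^{p-1}|\nabla\eta| ,
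\end{align*}
where the term containing $\nabla w$ was dropped by monotonicity. Young's inequality gives $\int J^pw\eta^p\le ca^{-p}\int|\nabla\eta|^p$, and the lemma follows.
\end{proof}

\begin{lemma}\label{cutoff}
Let $L\ge1$ and let $u$ be a subsolution in $B^+_{4L}$, continuous on the closure, with $|u|\le A$. There is a subsolution $u^\flat$ in $\R^n_+$, continuous on the closure and $p$-harmonic in $B_{4L}^+$, such that $|u^\flat|\le A$, $u^\flat\le u$ on $\Delta_{4L}$, $u^\flat=-A$ for $|z|\ge4L$, and for $\ep>0$
\[
\big|\{x:|x|<L,\ u^\flat(x,1)<u(x,1)-2\ep\}\big|\le c(n,p,A,\ep)L^{n-p}.
\]
\end{lemma}

\begin{proof}
Let $0\le\chi\le1$ be continuous, equal to $1$ for $|z|\le3L$ and to $0$ for $|z|\geq4L$. Solve the Dirichlet problem in $B^+_{4L}$ with data $\chi(u+A)-A$, and extend the solution by $-A$. Only the last assertion needs proof. For almost every $x$ in the set in question, the integral of $|\nabla(u-u^\flat-\ep)^+|^p$ over $\{x\}\times[0,1]$ is at least $\ep^p$. Now apply Lemma \ref{energy} with $\eta\in C_0^\infty(B(0,3L))$, $\eta=1$ on $B(0,2L)$, and $|\nabla\eta|\le c/L$.
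\end{proof}

Since $p>1$, the exceptional set is a small fraction of $\{|x|<L\}$ when $L$ is large. The next lemma is a stability statement; related perturbation results are in \cite{K}.

\begin{lemma}\label{stable}
Let $(g_m)$ be full, $f\in C(\ar\Om)$, $0\le f\le1$, and $h\in[0,1]$. If $f_m=g_mf+(1-g_m)h$, then $\hat f_m\to\hat f$ locally uniformly in $\Om$.
\end{lemma}

\begin{proof}
Let $u$ be a subsequential limit of $\hat f_m$. Fix $\xi\in\ar\Om$, $\ep>0$, and a ball $B$ centered at $\xi$ with $f\le f(\xi)+\ep$ on $\ar\Om\cap B$. On this set $\hat f_m\le v_m:=f(\xi)+\ep+1-\hat g_m$. Take $0\le\eta\in C_0^\infty(B)$ equal to $1$ near $\xi$. By Lemma \ref{energy}, the functions $\eta(\hat f_m-v_m-\ep)^+$ are bounded in $W_0^{1,p}(\Om\cap B)$. Their pointwise limit $\eta(u-f(\xi)-2\ep)^+$ therefore lies in this space. Lemma \ref{holder} gives $\limsup_{z\to\xi}u\le f(\xi)+2\ep$. The same argument applies to $1-u$. So $u$ has boundary values $f$, and $u=\hat f$.
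\end{proof}

\subsection{Flat cubes}
From now on a \emph{cube} $Q$ is a Whitney cube of $\Om$, that is, a maximal closed dyadic cube in $\Om$ with $100\diam Q\le\dist(Q,\ar\Om)$. Distinct cubes that touch are \emph{neighbors}. Given $R\ge4$ and $N\ge2$, we call $Q$ \emph{flat} if for each $z\in Q$ there is a similarity $T$, of ratio $r$ say, with $T(e_n)=z$ and
\begin{equation}\label{flat}
\tfrac12r(y+1/N)\le\delta(T(x,y))\le2r(y+1/N)\quad\text{for }(x,y)\in\overline{B_R^+}.
\end{equation}
Put $D=T(B_R^+)$. The following are immediate from \eqref{flat}.
\begin{enumerate}
\item[(F1)] $\bar D\subset\Om$, $r\approx\ell(Q)$, and $Q$ and its neighbors lie in $T(B(e_n,1/4))$.
\item[(F2)] Cubes meeting $T(\Delta_R)$ have side $\approx r/N$. Each of them meets at most $c$ of the sets $T(I)$, $I\in\mathcal D(R,N)$, and each $T(I)$ meets at most $c$ cubes.
\item[(F3)] At most $c(RN)^{n-1}$ cubes meet $\bar D$. Their sides lie in $[r/(cN),cRr]$.
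\end{enumerate}

\begin{lemma}\label{packing}
Fix $R$ and $N$. In $\R^n_+$ every cube is flat. In a bounded $C^1$ domain every sufficiently small cube is flat. In a bounded Lipschitz domain there is $C_1=C_1(\Om,R,N)$ such that, for $\xi\in\ar\Om$ and small $\rho$, the nonflat cubes in $B(\xi,\rho)$ satisfy $\sum\ell(Q)^{n-1}\le C_1\rho^{n-1}$.
\end{lemma}

\begin{proof}
Suppose that, within distance $K\ell(Q)$ of $Q$, the boundary is a graph lying within $\ep\ell(Q)$ of a hyperplane. If $K$ is large and $\ep$ is small, depending on $\Om, R,N$, then $Q$ is flat: let $T$ map $\{y=-1/N\}$ onto the hyperplane. This gives the first two assertions.

The third then follows from the weak geometric lemma for Lipschitz graphs \cite{D,DS}. It states that if $\Theta:\R^{n-1}\to\R$ is Lipschitz, $K\ge1$, and $\ep>0$, then the dyadic $I\subset\R^{n-1}$ for which no affine function is within $\ep\ell(I)$ of $\Theta$ on $KI$ satisfy $\sum_{I\subset I_0}\ell(I)^{n-1}\le C\ell(I_0)^{n-1}$ for all dyadic $I_0$.
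\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec3}

\subsection{Bounds for the critical dimension}

\begin{lemma}\label{drop}
There is $\kappa=\kappa(p)>0$ with $d\le n-1-\kappa$.
\end{lemma}

\begin{proof}
We first work in the plane. Replace the function of Theorem \ref{thm1.2} by $\pm\Phi(Yz)$, with $Y$ a large integer. Writing $\Phi_0(x)=\Phi(x,0)$, we may then assume that
\[
\int_0^1\Phi_0\,dx=-4b<0\qquad\text{and}\qquad|\Phi(x,1)|\le b/8 .
\]
In this proof $C$ depends only on $p$ and $\Phi$. For integers $L\ge2$ and $0\le j\le k$ put
\[
S_j(x)=\sum_{i=1}^j\Phi_0(L^ix),\qquad y_j=\sum_{i=j+1}^kL^{-i}.
\]
Let $v$ be a bounded $p$-harmonic function in $\R^2_+$ with boundary values $S_k$, obtained as a limit of solutions in large half disks. We claim that if $L$ is large, independently of $k$, then
\begin{equation}\label{ind}
v(x,y_j)\ge S_j(x)-(k-j)b\qquad\text{for }x\in\R,\ 0\le j\le k .
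\end{equation}

This is clear for $j=k$. Assume it for some $j\ge1$. Fix $x_0\in\R$, put $\sigma(x)=S_{j-1}(L^{-j}x)$, and let
\[
w(x,y)=v(L^{-j}x,\,y_j+L^{-j}y)+(k-j)b-\sigma(x_0).
\]
To get \eqref{ind} for $j-1$ we must show that $w(x_0,1)\ge-b$. Let $\beta=\alpha/2$, with $\alpha$ from Lemma \ref{holder} for $\R^2_+$. Since $\Phi_0$ is $\beta$-H\"older and $\sigma(x)=\sum_{i=1}^{j-1}\Phi_0(L^{-i}x)$, we have
\begin{equation}\label{wlow}
w(x,0)\ge\Phi_0(x)+\sigma(x)-\sigma(x_0)\ge\Phi_0(x)-C(|x-x_0|/L)^\beta .
\end{equation}
Let $M(r)$ be the supremum of $\max(-w,0)$ on the half disk of radius $r$ about $(x_0,0)$. By \eqref{wlow} and Lemma \ref{holder}, for $K>1$,
\[
M(r)\le C\big(1+(Kr/L)^\beta\big)+cK^{-\alpha}M(Kr).
\]
Fix $K$ with $cK^{-\alpha}\le K^{-\beta}/2$ and iterate. As $M$ is bounded, we get $M(L)\le A$, where $A\ge\sup|\Phi|$ depends only on $p$ and $\Phi$.

Apply Lemma \ref{cutoff} to $\Phi$ in $B^+_{4L_0}$, with this $A$, with $2\ep=b/8$, and with $L_0$ an integer. Some interval $[m,m+1]\subset[-L_0,L_0]$, $m\in\mathbb Z$, meets the exceptional set in measure at most $CL_0^{1-p}$. Also $|\nabla\Phi^\flat(x,1)|\le cA$ on this interval. So we can fix $L_0=L_0(p,\Phi)$ such that $\Phi^\flat(x,1)\ge-b/2$ on $[m,m+1]$.

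Choose $l\in\mathbb Z$ with $x_0-l\in[m,m+1]$. The half disk $(l,0)+B^+_{4L_0}$ lies within distance $5L_0$ of $(x_0,0)$. Take $L>5L_0$ so large that $C(5L_0/L)^\beta\le b/2$ in \eqref{wlow}. Then $w(x,y)+b/2\ge\Phi^\flat(x-l,y)$ on the boundary of this half disk, and hence inside it. Thus $w(x_0,1)\ge-b$, and \eqref{ind} is proved. Since $y_0<1$, the case $j=0$ and the minimum principle give $v(0,1)\ge-kb$.

Next fix $t>0$ with $\int_0^1e^{t\Phi_0}dx\le e^{-3tb}$. Up to an error $C/L$, the value $\Phi_0(L^ix)$ depends only on the $(i+1)$st digit of $x$ in base $L$. The digits are independent, so for $L$ large
\[
\int_0^1e^{tS_k}dx\le\Big(e^{Ct/L}\int_0^1e^{t\Phi_0}dx\Big)^k\le e^{-2tbk}.
\]
Fix such an $L$ with $\kappa:=tb/\log L<1$. Put $N=L^k$ and, in $\R^n_+$,
\[
\phi(x,y)=t\,\frac{v(x_1,y)+kb}{\log N}.
\]
Then $\phi(e_n)\ge0$, and $\phi$ is bounded above independently of $k$. Because $|S_k'|\le CN$,
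\[
Z(\phi,R,N)\le c(n,R)\,C N^{n-1}e^{tbk}\int_0^1e^{tS_k}dx\le c(n,R)\,CN^{n-1-\kappa}.
\]
So every $s>n-1-\kappa$ is admissible.
\end{proof}

We now convert the functions in \eqref{adm} into subsolutions that are very negative far away.

\begin{lemma}\label{cell}
Let $d<s\le n-1$. There are $R\ge4$ and $\gamma>0$ such that for infinitely many $N$ some bounded subsolution $\psi$ in $\R^n_+$, continuous on the closure, satisfies
\[
\psi\ge\gamma\ \text{ on }\bar B(e_n,1/2),\qquad\psi\le-n\ \text{ for }|z|\ge R,\qquad Z(\psi,R,N)\le N^{s-\gamma}.
\]
In particular $\psi\le n$ on $\ar\R^n_+$.
\end{lemma}

\begin{proof}
Take an admissible $s_0<s$, with constant $A\ge n+1$, and put $\ep=\min(s-s_0,1)/8$. Let $L$ be large, and let $\phi$ satisfy \eqref{adm} in $B^+_{5L}$ with exponent $s_0$. In $B^+_{4L}$ let $u$ be the maximum of $-A$ and the functions $\phi(x-k,y)$, where $k\in\mathbb Z^{n-1}$ and $|k|\le L-1$.

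By Harnack's inequality for $A-\phi$ and the gradient estimate, there is $\rho=\rho(n,p,A,\ep)<1/2$ such that on each ball $B_k=B((k,1),\rho)$ we have $u\ge-\ep$, and $u^\flat$ oscillates by at most $\ep$. The disks $B_k\cap\{y=1\}$ have total measure at least $c^{-1}(\rho L)^{n-1}$. Fix $L$, independently of $N$, so that this exceeds the bound in Lemma \ref{cutoff}. Then $u^\flat\ge-4\ep$ on some $B_k$.

Cover $\bar B(e_n,1/2)$ by at most $c(\rho)$ balls $T_i(B_k)$, where $T_i(x,y)=(t_ix+x_i,t_iy)$, $1/2\le t_i\le3/2$, and $|x_i|\le2L$. Put
\[
\psi=5\ep+\max_i u^\flat\circ T_i^{-1},\qquad R=8L,\qquad\gamma=\ep .
\]
The first two properties are clear. Since $u^\flat\le u$ on $\Delta_{4L}$, we have $Z(\psi,R,N)\le CN^{5\ep}(N^{s_0}+N^{n-1-A})$ with $C$ independent of $N$. This gives the third property for large $N$.
\end{proof}

\begin{lemma}
$d\ge(n-1)/2$.
\end{lemma}

\begin{proof}
Otherwise apply Lemma \ref{cell} with $d<s<(n-1)/2$. Call $\tau\in N^{-1}\mathbb Z^{n-1}$ bad if $\psi(x,0)+\psi(x+\tau,0)>0$ for some $x$. Both points then lie in $\Delta_R$, so two grid cubes differing by $\tau$ contribute at least $1$ to $Z(\psi,R,N)^2$. Hence there are at most $N^{2s}$ bad vectors. For large $N$ some $\tau$ with $|\tau|\le1/2$ is therefore not bad. The subsolution $\psi(x,y)$ is then at most the supersolution $-\psi(x+\tau,y)$ on $\ar B^+_{R+1}$. Comparison at $e_n$ gives $\gamma\le-\gamma$, a contradiction.
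\end{proof}

This proves \eqref{bounds}.

\subsection{Subsolutions attached to cubes}

\begin{lemma}\label{local}
The following holds for some $s\in(d,n-1)$, and for every $s\in(d,n-1)$ if $\Om$ is $\R^n_+$ or $C^1$. There are $M\ge1$, $\theta\in(0,1]$, $\ell_*>0$ (with $\ell_*=\infty$ for $\R^n_+$), and weights $\theta\ell(Q)^s\le w(Q)\le\ell(Q)^s$, such that each cube with $\ell(Q)<\ell_*$ lies in an open set $D_Q\Subset\Om$ carrying a subsolution $\phi_Q\in C(\bar D_Q)$ with
\begin{equation}\label{contract}
|\phi_Q|\le M,\qquad\phi_Q\ge1\text{ on }Q,\qquad\sum_{Q'}w(Q')e^{a(Q,Q')}\le\tfrac12w(Q).
\end{equation}
Here $Q'$ runs over the cubes meeting $\ar D_Q$, and $a(Q,Q')=\max_{Q'\cap\ar D_Q}\phi_Q$.
\end{lemma}

\begin{proof}
Fix $s_1\in(d,n-1)$, and take $R,\gamma,N,\psi$ from Lemma \ref{cell} for $s_1$, with $\gamma\log N\ge1$. If $Q$ is flat, take $T$ as in \eqref{flat} for the center of $Q$, and put
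\[
D_Q=T(B_R^+),\qquad\phi_Q=(\log N)\,\psi\circ T^{-1}.
\]
Use (F2) on the flat part of $\ar D_Q$ and (F3) on the spherical part. For $s_1\le s\le n-1$ we get
\begin{equation}\label{flatsum}
\begin{split}
\sum_{Q'}\ell(Q')^se^{a(Q,Q')}&\le c(r/N)^sZ(\psi,R,N)+c(RN)^{n-1}(Rr)^sN^{-n}\\
&\le c(R)(N^{-\gamma}+N^{-1})\,\ell(Q)^s .
\end{split}
\end{equation}
If $\Om$ is $\R^n_+$ or $C^1$, we take $N$ large, $s=s_1$, and $w(Q)=\ell(Q)^s$, and Lemma \ref{packing} finishes the proof.

In a Lipschitz domain put $w(Q)=\theta\ell(Q)^s$ for flat cubes and $w(Q)=\ell(Q)^s$ for the others. Let $Q$ be nonflat with small side $\ell$. Choose coordinates in which $\Om$ is locally $\{y>\Theta(x)\}$, $\Theta(0)=0$, and the center of $Q$ is on the $y$ axis. For $L$ large let
\[
G=\{|x|<L\ell,\ 0<y-\Theta(x)<L\ell\}.
\]
Let $h$ be $p$-harmonic in $G$, with continuous boundary values in $[0,1]$ that equal $1$ on the top and side, and $0$ on the part of the bottom where $|x|\le L\ell/2$. By Lemma \ref{holder}, $h\le c_1L^{-\alpha}$ on $Q$. Put
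\[
\phi_Q=2-L^\alpha h/c_1,\qquad D_Q=G\cap\{y-\Theta(x)>2^{-j}\ell\},
\]
where $j\in\{1,\dots,J\}$ is still to be chosen.

At most $c(L\ell/\rho)^{n-2}$ cubes of side $\rho$ meet the side of $G$. So the cubes meeting the top or side satisfy $\sum\ell(Q')^{n-1}\le c(L\ell)^{n-1}$. The cubes meeting the bottom of $D_Q$ have side $\approx2^{-j}\ell$ and satisfy the same bound. Each cube meets this bottom for at most $c$ values of $j$. By Lemma \ref{packing} we can thus choose $j$ so that the nonflat cubes meeting the bottom satisfy $\sum\ell(Q')^{n-1}\le cC_1(L\ell)^{n-1}/J$. For $s=n-1$ it follows that
\begin{equation}\label{nonflat}
\frac1{w(Q)}\sum_{Q'}w(Q')e^{a(Q,Q')}\le cL^{n-1}\big(e^{-L^\alpha/c_1}+\theta+C_1/J\big).
\end{equation}

Choose $L$, and then $\theta$, so that the first two terms on the right add up to at most $1/8$. Next choose $N$ so that \eqref{flatsum} is at most $\theta\ell(Q)^s/2$. This gives \eqref{contract} for flat cubes and fixes $C_1$. Then choose $J$ so that \eqref{nonflat} is at most $1/4$. Replacing $n-1$ by a smaller $s$ multiplies the left side of \eqref{nonflat} by at most $(c2^J)^{n-1-s}$. We choose $s\in[s_1,n-1)$ so that this factor is at most $2$, and finally take $\ell_*$ small.
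\end{proof}

\subsection{Construction of full sequences}
Let $s$ be as in Lemma \ref{local}. To finish the proof of Theorem \ref{thmA} it suffices to find a full sequence with $\HH^s_\infty(\supp g_m)\to0$, since the same sequence then serves for all larger exponents.

A \emph{path} of length $k$ from $Q_0$ is a sequence of cubes $Q_0,\dots,Q_k$ such that $\ell(Q_i)<\ell_*$ and $Q_{i+1}$ meets $\ar D_{Q_i}$ for $i<k$. Its \emph{score} is $U=\sum_{i<k}a(Q_i,Q_{i+1})$. By \eqref{contract},
\begin{equation}\label{paths}
\sum_{\text{paths of length }k}w(Q_k)e^U\le2^{-k}w(Q_0).
\end{equation}
Given $\ep\in(0,1)$, put $\lambda=M^{-2}$ and define $\Lambda$ by $e^{-\lambda\Lambda}=\ep$. Fix $Q_0$ with $\ell(Q_0)^s<\theta e^{-\Lambda}\ell_*^s$. By \eqref{paths}, any path ending in a cube of side at least $\ell_*$ has $U<-\Lambda$. Let $\mathcal G_k$ be the finite set of last cubes of paths of length $k$ with $U\ge-\Lambda$. Then
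\begin{equation}\label{small}
\sum_{Q\in\mathcal G_k}\ell(Q)^s\le\theta^{-1}e^\Lambda2^{-k}\ell(Q_0)^s .
\end{equation}

Let $\xi_Q$ be a point of $\ar\Om$ nearest to $Q$. Choose a continuous $g:\ar\Om\to[0,1]$ that equals $1$ on the balls $B(\xi_Q,K\ell(Q))$, $Q\in\mathcal G_k$, and is supported in the union of their doubles. Put $v=1-\hat g-\ep$. If $K=K(\ep)$ is large and $k$ is large, Lemma \ref{holder} gives $v\le0$ on every $Q\in\mathcal G_k$. We claim that for each path of length $j\le k$ with score $U$,
\begin{equation}\label{back}
v\le e^{-\lambda(U+\Lambda)}\quad\text{on }Q_j .
\end{equation}

If $U<-\Lambda$, this holds because $v\le1$. If $U\ge-\Lambda$ and $j=k$, it holds because $Q_k\in\mathcal G_k$. In the remaining case $j<k$ and $\ell(Q_j)<\ell_*$, and we use downward induction on $j$. Write $\phi=\phi_{Q_j}$. Applying \eqref{back} to all one-step extensions of the path gives
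\[
v\le e^{-\lambda(U+\Lambda)}e^{-\lambda\phi}\le e^{-\lambda(U+\Lambda)}(1+\lambda-\lambda\phi)\quad\text{on }\ar D_{Q_j}.
\]
Here we used $e^{-t}\le1-t+t^2$ for $|t|\le1$, and $\lambda^2M^2=\lambda$. The right side is a supersolution, so it dominates $v$ in $D_{Q_j}$. Since $\phi\ge1$ on $Q_j$, \eqref{back} follows.

Taking $j=0$ we find $\hat g\ge1-2\ep$ on $Q_0$. Now let a compact subset of $\Om$ be given. If $\Om=\R^n_+$, cover it by finitely many cubes $Q_0$. If $\Om$ is bounded, cover instead $\Om\cap\{\delta=\rho\}$ for a small $\rho$, and use the minimum principle. In both cases the maximum $g$ of the corresponding functions, all formed with the same $k$, has $\hat g\ge1-2\ep$ on the given set. By \eqref{small}, $\HH^s_\infty(\supp g)\to0$ as $k\to\infty$. This proves Theorem \ref{thmA}.\qed

\begin{remark}\label{radii}
If $\Om$ is $\R^n_+$ or $C^1$, we can arrange that the radii of the balls covering $\supp g$ lie in $[\rho^8,\rho]$, with $\rho$ as small as we please.
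\end{remark}

Indeed, a step into a cube meeting $T(\Delta_R)$ adds at most $n\log N$ to the score and multiplies the side by at most $c/N$. Any other step adds at most $-n\log N$ and multiplies the side by at most $cR$. A path with $U\ge-\Lambda$ thus has at least $k/2-\Lambda$ steps of the first kind. So for $Q\in\mathcal G_k$,
\[
(cN)^{-k}\le\ell(Q)/\ell(Q_0)\le(cR)^kN^{\Lambda-k/2}.
\]
We may assume $N>(cR)^8$, and then $\rho=N^{-k/4}$ works for large $k$.

\section{Proof of Theorem \ref{thmB}}\label{sec4}

\subsection{Construction of examples}
By Theorem \ref{thmA} there is a full sequence with
\begin{equation}\label{diag}
\HH_\infty^{d_\Om+1/m}(\supp g_m)<2^{-m}.
\end{equation}
The set $E=\limsup_m\supp g_m$ then has dimension at most $d_\Om$.

To prove $(a)$, let $h_k=1$ for odd $k$ and $h_k=0$ for even $k$. Start with $f_0=0$, $r_0=1$, $m_0=0$. Given $f_{k-1},r_{k-1},m_{k-1}$, put
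\[
K_k=\{z\in\Om:\delta(z)\ge r_{k-1}/k,\ |z|\le k\},\qquad f_k=g_{m_k}f_{k-1}+(1-g_{m_k})h_k .
\]
By Lemma \ref{stable} we can choose $m_k>m_{k-1}$ so that $|\hat f_k-\hat f_{k-1}|\le2^{-k}$ on $K_k$. By uniform continuity we can then choose $r_k<r_{k-1}/2$ so that $|\hat f_k(z)-f_k(\xi)|\le2^{-k}$ whenever $\xi\in\ar\Om$ and $|z-\xi|\le r_k$.

The $\hat f_k$ converge to a $p$-harmonic function $u:\Om\to[0,1]$, and $|u-\hat f_k|\le2^{-k}$ on $K_{k+1}$. Take a nontangential curve ending at $\xi\notin E$. For large $k$ we have $f_k(\xi)=h_k$, and the curve contains a point $z_k\in K_{k+1}$ with $|z_k-\xi|=r_k$. Hence $|u(z_k)-h_k|\le2^{1-k}$, which proves $(a)$.

Part $(b)$ is the case $j=1$ of the next lemma, because $F_1\subset E$.

\begin{lemma}\label{product}
Fix $z_0\in\Om$. Every full sequence has a subsequence $(g_k)$ with the following property. Put $F_j=\bigcap_{k\ge j}\supp g_k$ and $F=\bigcup_jF_j$. Then there are $p$-harmonic functions $v_j:\Om\to(0,1]$ with $v_j(z_0)\ge1-2^{-j}$ that vanish continuously on $\ar\Om\sem F_j$. Moreover $\om_p(F)=1$ and $\om_p(\ar\Om\sem F)=0$. Given finitely many full sequences, the same indices can be used for all.
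\end{lemma}

\begin{proof}
Write $f_{j,k}=g_j\cdots g_k$ and $f_{j,j-1}=1$. By Lemma \ref{stable} with $h=0$, we can choose the $g_k$ successively so that $\hat f_{j,k}(z_0)\ge\hat f_{j,k-1}(z_0)-2^{-k-1}$ for all $j\le k$. Any sufficiently late term will do at each stage. Let $v_j$ be the decreasing limit of $\hat f_{j,k}$ as $k\to\infty$. If $\xi\notin F_j$, then $f_{j,k}(\xi)=0$ for some $k$, so $v_j\to0$ at $\xi$. In $\R^n_+$ also $v_j\to0$ at infinity. By comparison $\om_p(\cdot,F)\ge v_j$, and by definition $\om_p(\cdot,\ar\Om\sem F)\le1-v_j$. Now let $j\to\infty$.
\end{proof}

\subsection{A random walk on cubes}
For the rest of this section $\Om$ is $\R^n_+$ or a $C^1$ domain. Fix $0<\sigma<s<d$ and put $\ep=(s-\sigma)/(12n)<1/12$. We construct a walk that has large entropy and along which $u$ increases on average. The use of entropy follows \cite{KW}. The idea of favoring the directions in which $u$ grows, in order to bound its variation, goes back to Bourgain \cite{B}; see \cite{FMR,F} for recent work on the harmonic case.

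\begin{lemma}\label{gibbs}
There is $R\ge4$ such that the following holds for all large $N$. Let $u$ be $p$-harmonic in $B_R^+$ and continuous on the closure, and put $m=\max u-u(e_n)$. Then there is a positive probability vector $(\mu_I)_{I\in\mathcal D(R,N)}$ with
\[
\sum_I\mu_I\max_Iu\ge u(e_n)-\ep m\qquad\text{and}\qquad-\sum_I\mu_I\log_N\mu_I\ge s .
\]
\end{lemma}

\begin{proof}
Let $A=n/\ep$. Since $s$ is not admissible, there is $R$ such that \eqref{adm} has no solution for large $N$. If $m=0$, then $u$ is constant and the uniform distribution works. Otherwise normalize so that $u(e_n)=0$ and $m=1$. Put $b_I=\ep+\max_Iu$ and $P(t)=\log_N\sum_IN^{tb_I}$.

For $0\le t\le A$ the function $tu$ fails \eqref{adm}, so $P(t)\ge s+t\ep$. In particular $P(A)>n\ge P(0)$ for large $N$. Hence the minimum of $P$ on $[0,A]$ is attained at some $t<A$, where $P'(t)\ge0$ and $tP'(t)=0$. Put $\mu_I=N^{tb_I-P(t)}$. Then $\sum\mu_Ib_I=P'(t)\ge0$, and $-\sum\mu_I\log_N\mu_I=P(t)-tP'(t)\ge s$.
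\end{proof}

Let $u$ be $p$-harmonic in $\Om$ and bounded above. Take $R$ as in Lemma \ref{gibbs} and $N$ large. Choose $\ell_*$ so that all cubes of side less than $\ell_*$ are flat, and call these cubes \emph{small}. Write $u(Q)=\max_Qu$. For small $Q$, take $T$ as in \eqref{flat} for a point of $Q$ where this maximum is attained, and put
\[
D=T(B_R^+),\qquad m(Q)=\max_{\bar D}u-u(Q).
\]
Apply Harnack's inequality and the gradient estimate to $\max_{\bar D}u-u$. By (F1) we get
\begin{equation}\label{harn}
|u-u(Q)|+\ell(Q)|\nabla u|\le c_0m(Q)\quad\text{on $Q$ and its neighbors.}
\end{equation}

Define a Markov chain $(Q_k)$, started at a cube $Q_0$ of side $\ell_0$. From a small cube $Q$ it makes one of the following moves.
\begin{enumerate}
\item[(i)] With probability $3\ep$ it goes to a fixed cube containing a maximum point of $u$ on $\bar D$.
\item[(ii)] With probability $\ep/c_0$ it goes to a uniformly chosen neighbor of $Q$.
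\item[(iii)] Otherwise it \emph{descends}. It chooses $I$ with the probability $\mu_I$ given by Lemma \ref{gibbs} for $u\circ T$, and goes to a fixed cube containing a maximum point of $u$ on $T(I)$.
\end{enumerate}
At a cube that is not small, the chain stops and stays there. We regard the types of the moves as an infinite independent sequence. Each is a descent with probability at least $1-4\ep$.

The expected increase of $u(Q_k)$ in a move from $Q$ is at least $(3\ep-\ep-\ep)m(Q)$. So $u(Q_k)$ is a submartingale. If $G(Q)$ denotes the expected number of visits to $Q$, then
\begin{equation}\label{green}
\ep\sum_{Q\text{ small}}G(Q)m(Q)\le\sup_\Om u-u(Q_0)<\infty .
\end{equation}

By (F1)--(F3), with $K=cR$, every move from $Q$ to $Q'$ satisfies
\begin{equation}\label{moves}
\frac{\ell(Q)}{KN}\le\ell(Q')\le K\ell(Q),\qquad\diam(Q\cup Q')\le K\ell(Q),
\end{equation}
and a descent satisfies $\ell(Q')\le K\ell(Q)/N$. Count descents with different $I$ as different moves. By \eqref{moves} and (F2), at most $cK^n\log(K^2N)$ moves lead into any given cube. We fix $N$ so large that this number and $K$ are at most $N^\ep$. Below, $C$ may depend on $n,p,\Om,\sigma,s,R,N$, but not on $u$ or $Q_0$.

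\begin{lemma}\label{frostman}
Let $k_0\ge1$ and $K^{k_0}\ell_0<\ell_*$. There is an event $\EE$ with $\PP(\EE)\ge1-C/k_0$ on which the chain never stops, $Q_k$ tends to a point $X\in\ar\Om$, and all $Q_k$ lie in $B(X,C(k_0)\ell_0)$. Moreover, for every ball,
\begin{equation}\label{frost}
\PP\big(\EE,\ X\in B(\xi,\rho)\big)\le C(k_0)(\rho/\ell_0)^\sigma .
\end{equation}
\end{lemma}

\begin{proof}
Put $Y_i=-\log_N\mu_I$ if the $i$th move is the descent labelled $I$, and $Y_i=0$ if it is another move. Put $Y_i=s$ if the chain has already stopped. Given the past, $Y_i$ has mean at least $(1-4\ep)s$ and second moment at most $C$. Let $\EE$ be the event that for every $k\ge k_0$ at most $5\ep k$ of the first $k$ types are not descents, and
\[
Y_1+\dots+Y_k\ge((1-4\ep)s-\ep)k .
\]
Doob's $L^2$ inequality on the blocks $2^ik_0\le k\le2^{i+1}k_0$ gives $\PP(\EE)\ge1-C/k_0$.

On $\EE$, as long as the chain runs, we have $\ell(Q_k)\le K^{k_0}\ell_0$ for $k\le k_0$, and
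\[
N^{-(1+\ep)k}\ell_0\le\ell(Q_k)\le\rho_k:=N^{-(1-6\ep)k}\ell_0\quad\text{for }k\ge k_0 .
\]
So it never stops. By \eqref{moves} it converges as stated, and $Q_k\subset B(X,C\rho_k)$ for $k\ge k_0$.

Suppose also that $X\in B(\xi,\rho_k)$, where $k\ge k_0$. By comparing volumes, there are at most $CN^{7n\ep k}$ possibilities for $Q_k$. Each is reached by at most $N^{\ep k}$ sequences of $k$ moves, and a sequence has probability at most $N^{-Y_1-\dots-Y_k}$. Therefore
\[
\PP\big(\EE,\ X\in B(\xi,\rho_k)\big)\le CN^{(7n\ep+2\ep+4\ep s-s)k}\le CN^{-\sigma k}\le C(\rho_k/\ell_0)^\sigma ,
\]
and \eqref{frost} follows.
\end{proof}

The chain need not approach $X$ nontangentially. The next lemma lets us apply \eqref{green} in spite of this.

\begin{lemma}\label{shadow}
Let $\ell_0$ be small enough, depending on $k_0$. If $a\ge1$ and $\ell(Q)\le\ell_0/a$, then
\[
\PP\big(\EE,\ \dist(X,Q)\le a\ell(Q)\big)\le C(a)G(Q).
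\]
\end{lemma}

\begin{proof}
Write $\ell=\ell(Q)$. On the event in question let $k$ be the last index with $\ell(Q_k)\ge\ell$, and put $Q'=Q_k$. By \eqref{moves}, $\ell\le\ell(Q')\le KN\ell$. Define the integer $j\ge1$ by $(j-1)\ell\le\dist(Q,Q')<j\ell$. Then $j\ell\le C(k_0)\ell_0$, and for each $j$ there are at most $Cj^n$ possibilities for $Q'$.

Since $\Om$ is Lipschitz, $Q'$ is joined to $Q$ by at most $C\log(2j)$ successive neighbors of side at most $Cj\ell$. These cubes are small if $\ell_0$ is small enough. Because of move (ii), the values of $G$ on neighboring small cubes are comparable. Hence
\begin{equation}\label{Gharn}
G(Q')\le(2j)^CG(Q).
\end{equation}

Next, $\dist(Q',X)\ge(j-1-a)\ell$, so \eqref{moves} gives
\begin{equation}\label{travel}
\sum_{i\ge0}\ell(Q_{k+i})\ge(j-1-a)\ell/K .
\end{equation}
Each term is at most $KN\ell$. So the first $\nu=\lfloor j/(2K^2N)\rfloor$ terms add up to at most $j\ell/(2K)$. Suppose that for every $i\ge\nu$ at most $5\ep i$ of the $i$ moves after time $k$ are not descents. Then the remaining terms add up to at most $C\ell$, which contradicts \eqref{travel} if $j\ge C(a)$.

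For a fixed time $k$, the failure of this supposition is independent of $Q_k$. By Hoeffding's inequality it has probability at most $Ce^{-j/C}$. Summing over $k$, $Q'$, and $j$, and using \eqref{Gharn}, we bound the probability in the lemma by
\[
C(a)\sum_{j\ge1}j^n(2j)^Ce^{-j/C}\,G(Q)\le C(a)G(Q).\qedhere
\]
\end{proof}

We can now prove $(c)$. Replacing $u$ by $-u$ if necessary, we assume that $u$ is bounded above. Fix $k_0$ with $\PP(\EE)\ge1/2$. Take $Q_0$ so small and so near the center of $B$ that both lemmas apply and $X\in B$ on $\EE$. By \eqref{harn}, Lemma \ref{shadow}, and \eqref{green}, the terms of \eqref{BV} with $\xi=X$ and $\ell(Q)\le\ell_0/a$ have a sum whose integral over $\EE$ is at most
\[
C(a)\sum_{Q\text{ small}}G(Q)m(Q)<\infty .
\]
There are only finitely many other terms. Taking $a=1,2,\dots$, we see that $X\in BV(u)\cap B$ almost surely on $\EE$. By \eqref{frost}, $\HH^\sigma_\infty(BV(u)\cap B)>0$. Since $\sigma<d$ was arbitrary, the proof of Theorem \ref{thmB} is complete.\qed

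\section{Proof of Theorem \ref{thmC}}\label{sec5}

Part $(a)$ follows from Lemma \ref{product}, applied to the sequence in \eqref{diag}. The other two parts rest on the following lemma.

\begin{lemma}\label{null}
Let $\Om$ be $\R^n_+$ or a $C^1$ domain, and let $0<\sigma<d$. For each $\eta>0$ there is $\rho>0$ such that, if $\delta(z)<\rho$, then
\[
\hat g(z)\le\eta+C(z,\eta)\,\HH^\sigma_\infty(\supp g)\quad\text{for all }g\in C(\ar\Om)\text{ with }0\le g\le1 .
\]
\end{lemma}

\begin{proof}
Run the chain for $u=\hat g$ from a cube containing $z$. Choose $k_0$ so that $\PP(\EE)\ge1-\eta$, and then $\rho$ so that Lemma \ref{frostman} applies. Neither choice depends on $g$. The submartingale $u(Q_k)$ takes values in $[0,1]$ and tends to $g(X)$ on $\EE$. Hence $u(z)\le u(Q_0)\le\eta+\PP(\EE,\,X\in\supp g)$. Now use \eqref{frost}.
\end{proof}

To prove $(b)$, let $\dim E<\sigma<d$. Take a relatively open set $O\supset E$ with $\HH^\sigma_\infty(O)$ as small as we please. Let $g_j$ be an increasing sequence of continuous functions with values in $[0,1]$ and compact support in $O$, eventually equal to $1$ on each compact subset of $O$. Then $\lim\hat g_j$ competes in the definition of $\om_p(\cdot,E)$. Lemma \ref{null} therefore gives $\om_p(z,E)\le\eta$ for $\delta(z)<\rho$. So the bounded $p$-harmonic function $\om_p(\cdot,E)$ vanishes on $\ar\Om$, and hence identically.

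To prove $(c)$ we intersect a set with a random copy of itself, as in the standard intersection theorems of \cite{M}. Since $d<n-1$, we can fix $0<\sigma<d<s<n-1$ with $8(s-\sigma)<n-1-s$. By Remark \ref{radii} there is a full sequence satisfying \eqref{diag} such that $\supp g_m$ is covered by balls with radii $r_i\in[\rho_m^8,\rho_m]$, where $\rho_m\to0$ and $\sum r_i^s\le1$ for large $m$.

If $\Om$ is a ball, let $\tau$ be a uniformly distributed rotation about its center. If $\Om=\R^n_+$, let $\tau$ be translation by a uniformly distributed vector in the unit ball of $\R^{n-1}$. The $i$th ball meets the image of the $j$th with probability at most $c\max(r_i,r_j)^{n-1}$. Cover each such intersection by the smaller of the two balls. Then the expected value of $\HH^\sigma_\infty(\supp g_m\cap\tau(\supp g_m))$ is at most
\[
c\sum_{i,j}\max(r_i,r_j)^{n-1}\min(r_i,r_j)^\sigma\le c\,\rho_m^{\,n-1-s-8(s-\sigma)}\longrightarrow0 .
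\]

Choose $\tau_m$ for which this bound holds, and put $g_m^1=g_m$ and $g_m^2=g_m\circ\tau_m^{-1}$. Both sequences are full. Choose continuous, compactly supported $b_m:\ar\Om\to[0,1]$, equal to $1$ near $\supp g_m^1\cap\supp g_m^2$, with $\HH^\sigma_\infty(\supp b_m)\to0$. By Lemma \ref{null}, every subsequential limit of $\hat b_m$ vanishes on $\ar\Om$. Thus $\hat b_m\to0$ locally uniformly. By Lemma \ref{stable}, the sequence $g_m^3=(1-b_m)g_{m'}$ is full if $m'=m'(m)\ge m$ is large enough. By construction,
\[
\supp g_m^1\cap\supp g_m^2\cap\supp g_m^3=\emptyset .
\]

Apply Lemma \ref{product} to the three sequences with the same indices. We obtain Borel sets $F^1,F^2,F^3$ with empty intersection such that $\om_p(F^i)=1$ and $\om_p(\ar\Om\sem F^i)=0$. Their dimensions are at most $d$ by \eqref{diag}, and at least $d$ by part $(b)$. The sets $E_i=\ar\Om\sem F^i$ have the required properties.\qed

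\section{Closing Remarks}\label{sec6}

Theorems \ref{thmB} and \ref{thmC} identify $d(n,p)$ through the extremal problem \eqref{adm}, but we have not computed it. It would be interesting to know how it behaves as $p\to2$, and whether the bound $(n-1)/2$ is approached as $p\to1$ or $p\to\infty$.

For Lipschitz domains our argument gives $d_\Om<n-1$, but not the sharp exponent. We do not know whether $d_\Om=d$ is always possible. Finally, our proof of Theorem \ref{thmC} $(c)$ uses a transitive group of isometries of the boundary, so it leaves open whether three null sets suffice in other domains.

\end{document}
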